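# The adaptive complexity of monotone submodular maximization is Θ(log n / (√ε log log n))

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, the number of rounds of parallel value queries needed to maximize a monotone submodular function under a cardinality constraint within a factor $1-1/e-\varepsilon$. For all $n^{-1/10}\le\varepsilon\le 1/2$, it is
$$\Theta\!\left(\frac{\log n}{\sqrt{\varepsilon}\,\log\log n}\right).$$
The lower bound improves the $\varepsilon^{-1/3}$ dependence proved by Li, Liu and Vondrák. The upper bound improves the $O(\varepsilon^{-2}\log n)$ rounds of previous algorithms, and is sublogarithmic for every fixed $\varepsilon$.

## 1. Introduction

Let $f:2^{[n]}\to\mathbb R_{\ge0}$ be monotone and submodular, and let $\mathrm{OPT}=\max_{|S|\le k}f(S)$. An *$r$-round algorithm* asks for values of $f$ in $r$ batches. The queries of a batch may depend on the algorithm's random bits and on the answers to earlier batches. Computation between batches is not charged. The algorithm has *ratio* $\rho$ if, on every instance, it outputs a set $S$ with $|S|\le k$ and $\mathbb E f(S)\ge\rho\,\mathrm{OPT}$.

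With polynomially many queries, the best possible constant ratio is $1-1/e$ [NWF78, NW78]. We study how many rounds it takes to come within $\varepsilon$ of it.

### Previous results

**Lower bounds.** Balkanski and Singer [BS18] introduced the model. They proved that, with polynomially many queries, any constant ratio requires $\Omega(\log n/\log\log n)$ rounds. Li, Liu and Vondrák [LLV20] proved that, for $r$ up to a small power of $n$, an $r$-round algorithm has ratio at most
$$1-\frac1e-\Omega\!\left(\min\left\{\frac1r,\frac{\log^2n}{r^3}\right\}\right).$$
This gives $\Omega(1/\varepsilon)$ rounds for $\varepsilon\ge1/\log n$, and $\Omega(\varepsilon^{-1/3}\log^{2/3}n)$ rounds for smaller $\varepsilon$, down to an inverse polynomial.

**Upper bounds.** Ratio $1-1/e-\varepsilon$ is achievable in $O(\varepsilon^{-2}\log n)$ rounds. See Balkanski, Rubinstein and Singer [BRS19a], Ene and Nguyễn [EN19], Fahrbach, Mirrokni and Zadimoghaddam [FMZ19], and Chekuri and Quanrud [CQ19].

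To our knowledge these are the best previous bounds. See [CUV26, HMM26] for recent discussions of the model.

### New results

**Theorem 1 (lower bound).** There are absolute constants $c_0,\varepsilon_0>0$ such that the following hold for all sufficiently large $n$ and every randomized algorithm making at most $\exp(n^{1/13})$ queries.

(a) If the algorithm uses $r\le n^{1/20}$ rounds, its ratio is at most
$$1-\frac1e-c_0\min\left\{1,\left(\frac{\ln n}{r\ln\ln n}\right)^2\right\}.$$

(b) If its ratio is $1-1/e-\varepsilon$ with $n^{-1/10}\le\varepsilon\le\varepsilon_0$, it uses at least $c_0\ln n/(\sqrt\varepsilon\,\ln\ln n)$ rounds.

**Theorem 2 (upper bound).** For all $n\ge16$ and $0<\varepsilon\le1/2$, there is a randomized algorithm with ratio $1-1/e-\varepsilon$ that makes $\mathrm{poly}(n,1/\varepsilon)$ queries in
$$O\!\left(\frac{\log n}{\sqrt\varepsilon\,\log\log n}\right)$$
rounds.

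For $\varepsilon_0<\varepsilon\le1/2$, the bound of [BS18] already matches Theorem 2. This gives the statement in the abstract. In particular, the $\log\log n$ in the bound of [BS18] cannot be removed.

Some polynomial restriction on $\varepsilon$ is necessary in Theorem 1, since the greedy algorithm uses at most $n$ rounds. We have not optimized the exponent $1/10$, the constants, or the number of queries in Theorem 2.

Sections 2 and 3 prove the two theorems. They are independent and use separate notation.

## 2. The lower bound

The instance has $m$ public blocks. Each hides a chain of about $L=\Theta(\log n/\log\log n)$ nested sets. The sets can be discovered only one per round, and one block after another. An algorithm that has not discovered them all loses $\Omega(1/m^2)$.

We use several ideas from [LLV20]: an exponential objective with a penalty between consecutive layers, the product rule for combining functions, and the linear continuation $\gamma$ that plants the optimum. Revealing one layer per round goes back to [BS18]. Flattening a function near its symmetric region is the symmetry gap technique [FMV11, V13].

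The main new feature is that the optimum is spread over all blocks, and each term of the objective involves just two neighboring blocks. This permits a strong quadratic coupling along a path, as in Nesterov's lower bound for smooth convex optimization [N04]. We produce the coupling by averaging over two linear forms. A similar averaging produces a quadratic loss in the streaming lower bound of [HMM26].

### 2.1 The hidden sets

Let $n$ be large and let $m$ be an integer with $2\le m\le n^{1/20}$. Put
$$\omega=n^{-1/8},\qquad \kappa=\lceil n^{1/3}\rceil,\qquad D=\left\lceil\frac{4\ln n}{\omega}\right\rceil,\qquad L=\left\lfloor\frac{\ln n}{5\ln\ln n}\right\rfloor,\qquad k=m\kappa .$$
Then $L\ge4$, $L^L\le n^{1/5}$, $m^2\omega=o(1)$ and $mL\omega=o(1)$.

Fix disjoint blocks $Z_1,\dots,Z_m\subseteq[n]$, each of size $\kappa D^3L^{L-1}$. Their total size is at most $n^{23/24+o(1)}$. The remaining elements will not affect $f$.

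Independently in each block, choose a uniformly random chain
$$Z_j=A_{j,0}\supset A_{j,1}\supset\dots\supset A_{j,L+1}\supset A_{j,L+2}=O_j$$
with size ratios
$$\rho_s:=\frac{|A_{j,s}|}{|A_{j,s-1}|}=\begin{cases}1/D,& s\in\{1,L+1,L+2\},\\ 1/L,&2\le s\le L.\end{cases}$$
Thus $|O_j|=\kappa$, and $O=\bigcup_jO_j$ has size $k$. Set $Z_0=Z_m$ and $O_0=O_m$.

We identify a set $S$ with the point $x=\mathbf 1_S/\kappa$ of the box $[0,1/\kappa]^n$, and write $x(A)=\sum_{i\in A}x_i$. For $1\le j\le m$, define the following linear forms on the box:
$$a_{j,s}=x(A_{j,s}),\qquad \ell_j=\tfrac12x(Z_{j-1}\cup Z_j),\qquad o_j=x(O_{j-1}\cup O_j),$$
$$y_{j,0}=0,\qquad y_{j,s}=a_{j,s}-a_{j,s+1}\ \ (1\le s\le L),\qquad b_j=\sum_{s=1}^Ly_{j,s}=a_{j,1}-a_{j,L+1},$$
$$w_1=\ell_1-a_{1,1},\qquad w_j=a_{j-1,L+1}-a_{j,1}\ \ (j\ge2).$$
They satisfy the telescoping identity
$$\sum_{j=1}^m(w_j+b_j)=\ell_1-a_{m,L+1}.\tag{1}$$

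### 2.2 The objective

Fix a smooth function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and $0$ outside $[-3/2,3/2]$. Define the convex $C^1$ functions
$$H(u)=\begin{cases}0,&u\le0,\\u^2/2,&0\le u\le1,\\u-1/2,&u\ge1,\end{cases}\qquad\quad
\gamma(u)=\begin{cases}e^{-u},&0\le u\le2\omega,\\e^{-2\omega}(1+2\omega-u),&2\omega\le u\le1.\end{cases}$$
The function $\gamma$ is positive and decreasing, with $\gamma(u)\le e^{-u}$ and $\gamma(1)\le2\omega$.

Let $c\in(0,1/50]$ be a small absolute constant, fixed in Lemma 3. Put
$$\lambda_j=\ell_j-b_j/4,\qquad \lambda_j^\pm=\lambda_j\pm cw_j .$$
These forms involve only the coordinates in $Z_{j-1}\cup Z_j$, and their coefficients there lie in $[1/8,1]$. At $x=\mathbf 1_O/\kappa$ we have $b_j=w_j=0$ and $\lambda_j^\pm=1$.

Let $x^O$ be $x$ with the coordinates outside $O$ set to zero. Then $\lambda_j^\pm(x^O)\in[0,1]$ throughout the box. Define
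$$Q_j=\frac1L\sum_{s=1}^LH\big(Ly_{j,s}-2y_{j,s-1}-L\omega\big),\qquad V_j=\exp(-b_j/4+cQ_j),$$
$$W_j=\frac12\sum_{\pm}e^{-\lambda_j^\pm(x-x^O)}\,\gamma\big(\lambda_j^\pm(x^O)\big)\;-\;e^{-\lambda_j}\big(\cosh(cw_j)-1\big)\,\chi(w_j/\omega)\,\chi(o_j/\omega).$$
The objective is
$$f(S)=1-\frac1m\sum_{j=1}^m\max\{U_j,\omega\},\qquad U_j=V_jW_j .$$

**Lemma 3.** If $c$ is a sufficiently small absolute constant, then $f$ is monotone and submodular, takes values in $[0,1]$, and satisfies $f(O)\ge1-2\omega$.

*Proof.* Call a $C^1$ function $U$ on the box *admissible* if $U\ge0$ and every $-\partial_iU$ is nonnegative and nonincreasing in each coordinate. These conditions can be checked locally. Nonnegative combinations of admissible functions are admissible. So are products, because
$$-\partial_i(UV)=(-\partial_iU)V+U(-\partial_iV).$$
If $U$ is admissible, then $S\mapsto1-U(\mathbf 1_S/\kappa)$ is monotone and submodular, and so is its minimum with a constant. We show that $V_j$ and $W_j$ are admissible, dropping the index $j$.

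*The function $V$.* It depends only on $y_1,\dots,y_L$, which are masses of disjoint sets, so we differentiate in these variables. We have $0\le H'\le1$, and $0\le H''\le1$ where $H''$ exists. Hence $\partial_sQ\le1$ and $\partial_s\partial_tQ\ge-2$. It follows that
$$-\partial_sV\ge(\tfrac14-c)V\ge0,\qquad \partial_s\partial_tV\ge\big((\tfrac14-c)^2-2c\big)V\ge0 .$$
The second inequality holds at all but finitely many points of each line in direction $t$. This suffices, since $\partial_sV$ is continuous.

*The function $W$.* Its first term is admissible. Indeed, each factor is a nonnegative, nonincreasing, convex $C^1$ function of a linear form with nonnegative coefficients. The second term vanishes where $|w|>3\omega/2$ or $o>3\omega/2$.

It remains to consider the region where $|w|<2\omega$ and $o<2\omega$. There $\lambda^\pm(x^O)\le o<2\omega$, so the first term equals $e^{-\lambda}\cosh(cw)$. Thus
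$$W=e^{-\lambda}(1+R),\qquad R=\big(\cosh(cw)-1\big)\big(1-\chi(w/\omega)\chi(o/\omega)\big).\tag{2}$$
The coefficients of $w$ and $o$ lie in $[-1,1]$. For $d=0,1,2$, the partial derivatives of order $d$ of the two factors of $R$ are therefore $O(c^2\omega^{2-d})$ and $O(\omega^{-d})$, respectively. So $R$ and its first and second partial derivatives are $O(c^2)$, with absolute implied constants. For $i,i'\in Z_{j-1}\cup Z_j$ we get
$$-\partial_iW\ge e^{-\lambda}\big(\tfrac18-O(c^2)\big),\qquad \partial_i\partial_{i'}W\ge e^{-\lambda}\big(\tfrac1{64}-O(c^2)\big).$$
Both are positive for small $c$, and $W$ does not depend on other coordinates. Also $W\ge0$ by (2). Hence $W$ is admissible.

Finally, $U_j(0)=1$, so $f(\emptyset)=0$ and $0\le f\le1$. At $O$ we have $V_j=1$ and $W_j=\gamma(1)\le2\omega$. ∎

Call the term $j$ *heavy* for $S$ if $x(Z_{j-1})>\ln n$ or $x(Z_j)>\ln n$, and *light* otherwise. This does not depend on the hidden sets. Since $V_j\le1$ and $W_j\le\max_\pm e^{-\lambda_j^\pm}$,
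$$\max\{U_j,\omega\}=\omega\qquad\text{if $j$ is heavy.}\tag{3}$$
Directly from the definitions,
$$U_j=e^{-\ell_j+cQ_j}\,C(w_j)\qquad\text{if }o_j\le\omega,\tag{4}$$
where $C(w)=1+(\cosh(cw)-1)(1-\chi(w/\omega))\ge1$. Note that $C(w)=1$ for $|w|\le\omega$.

### 2.3 One set is revealed per round

List the sets $A_{j,s}$ with $1\le j\le m$ and $1\le s\le L+1$ in lexicographic order of $(j,s)$. Call them the *secrets*. The sets $O_j$ are not on the list.

For $0\le t<m(L+1)$, call $S$ *$t$-typical* if
$$a_{j,s}\le\rho_s\,a_{j,s-1}+\omega/4\tag{5}$$
for every block $j$ with $x(Z_j)\le\ln n$ and every $1\le s\le L+2$ such that $A_{j,s}$ is not among the first $t$ secrets.

For $s\in\{1,L+1,L+2\}$, inequality (5) gives $a_{j,s}\le\omega/2$. In particular, (4) applies to every light term of a $t$-typical set.

**Lemma 4.** If $S$ is a function of the first $t$ secrets, then $S$ is $t$-typical except with probability at most $m(L+2)\exp(-n^{1/12}/(8\ln n))$.

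*Proof.* Fix one of the inequalities (5). Condition on the first $t$ secrets and on $A_{j,s-1}$. Then $A_{j,s}$ is a uniformly random subset of $A_{j,s-1}$ of the prescribed size. So $|S\cap A_{j,s}|$ is hypergeometric, with mean $\rho_s|S\cap A_{j,s-1}|$ and sample size $|S\cap A_{j,s-1}|\le\kappa\ln n$.

By Hoeffding's inequality for sampling without replacement [H63], it exceeds its mean by $\omega\kappa/4$ with probability at most $\exp(-\omega^2\kappa/(8\ln n))$. Take a union bound. ∎

**Lemma 5.** There is a function $f_t$ of $S$ and the first $t+1$ secrets such that $f(S)=f_t(S)$ whenever $S$ is $t$-typical.

*Proof.* Heavy terms are constant by (3). For a light term $j$, use (4). The form $\ell_j$ is public. We show that each other ingredient is either determined by the first $t+1$ secrets or constant on $t$-typical sets.

Consider the $s$-th summand of $Q_j$. If $A_{j,s}$ is among the first $t$ secrets, then $A_{j,s+1}$ is among the first $t+1$, and the summand is determined. Otherwise the summand vanishes. For $s=1$ this is because $y_{j,1}\le\omega/2$. For $s\ge2$, inequality (5) gives
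$$Ly_{j,s}-2y_{j,s-1}\le(L+2)a_{j,s}-2a_{j,s-1}\le(L+2)\omega/4\le L\omega .$$

Now consider $C(w_j)$. For $j=1$ it is determined by the first secret. Let $j\ge2$. If $A_{j-1,L+1}$ is among the first $t$ secrets, then $A_{j,1}$ is among the first $t+1$, and $w_j$ is determined. Otherwise neither set is among the first $t$, so both have mass at most $\omega/2$. Then $C(w_j)=1$. ∎

### 2.4 Typical solutions lose $\Omega(1/m^2)$

**Lemma 6.** Let $c_1=c^2/(100e^2)$. If $|S|\le k$ and $S$ is $t$-typical for some $t<m(L+1)$, then $f(S)\le1-1/e-c_1/m^2$.

*Proof.* Every term satisfies $\max\{U_j,\omega\}\ge e^{-\ell_j}$. For light terms this follows from (4). For heavy terms, $e^{-\ell_j}\le n^{-1/2}\le\omega$.

Feasibility gives $\sum_j\ell_j\le m$. The tangent inequality $e^{-\ell}\ge(2-\ell)/e$ therefore gives $\frac1m\sum_je^{-\ell_j}\ge1/e$. It has slack at least $1/20$ when $\ell\notin[1/2,2]$. So if some $\ell_j\notin[1/2,2]$, then $1-f(S)\ge1/e+1/(20m)$, and we are done.

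Assume now that all $\ell_j\in[1/2,2]$. Then all terms are light, and (4) gives
$$1-f(S)\ge\frac1e+\frac1{e^2m}\sum_{j=1}^m\big(cQ_j+C(w_j)-1\big).\tag{6}$$
Since $H$ is convex and nondecreasing and $L\ge4$, Jensen's inequality gives
$$Q_j\ge H(b_j/2-L\omega).$$
We also have
$$C(w_j)-1\ge c^2H(w_j/2-L\omega).$$
Indeed, the right side vanishes unless $w_j>2\omega$, and in that case $C(w_j)-1=\cosh(cw_j)-1\ge c^2w_j^2/2$.

The last secret $A_{m,L+1}$ is not among the first $t$, so $a_{m,L+1}\le\omega/2$. By (1), the $2m$ arguments of $H$ in the last two displays have average
$$\frac{\ell_1-a_{m,L+1}}{4m}-L\omega\ge\frac1{10m}.$$
By Jensen's inequality again, the sum in (6) is at least $2mc^2H(1/(10m))=c^2/(100m)$. ∎

### 2.5 Proof of Theorem 1

Consider an algorithm with $r\le mL$ rounds, and fix its random bits. Simulate it with round $t$ answered by $f_{t-1}$, stopping if it exceeds its query bound. In the simulation, the queries of round $t$ depend only on the first $t-1$ secrets. The output depends only on the first $r$ secrets.

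Apply Lemma 4 and a union bound over at most $\exp(n^{1/13})+1$ sets. With probability at least $1-\omega$, every query of every round $t$ is $(t-1)$-typical, and the output is $r$-typical. On this event, Lemma 5 and induction on $t$ show that the simulation coincides with the real execution. Lemma 6 then gives
$$\mathbb Ef(S)\le1-1/e-c_1/m^2+\omega .$$
After averaging over the random bits, some fixed instance satisfies the same bound. We have $\mathrm{OPT}\ge1-2\omega$ and $\omega=o(1/m^2)$. Hence
$$\text{with at most $mL$ rounds, the ratio is less than }1-\frac1e-\frac{c_1}{2m^2}.$$

For (a), take $m=\max\{2,\lceil r/L\rceil\}$. For (b), take $\varepsilon_0=c_1/8$ and $m=\lfloor\sqrt{c_1/(2\varepsilon)}\rfloor$. In both cases $2\le m\le n^{1/20}$. ∎

## 3. The algorithm

The algorithm grows a fractional solution, as in continuous greedy [CCPV11]. It also maintains a distribution $v$ on the elements by multiplicative weights [AHK12]. Each main iteration either increases a potential of the solution or brings $v$ closer to the optimum in relative entropy. To increase the potential, it queries along an increasing chain and keeps only the profitable increments. Querying all prefixes of a chain at once is the idea of adaptive sequencing [BRS19b].

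Put
$$K=(\ln n)^{1/3},\qquad N=\left\lceil\frac{4\ln n}{\ln K}\right\rceil=\Theta\!\left(\frac{\log n}{\log\log n}\right),\qquad B=\lceil\log_2K\rceil .$$
Bounded $n$ can be handled by exhaustive search in one round. We therefore assume that $n$ is large enough that
$$K\ge16,\qquad BK\le N,\qquad K^2\ln K\le N,\qquad N^B\le n .$$

Until Section 3.6, assume that $0\le f\le1$ and that $f(O)=1$ for some unknown set $O$ of size $k$. Let $o=\mathbf 1_O/k$.

For $x\in\mathbb R_{\ge0}^n$, write $|x|=\sum_ix_i$. Vector inequalities are coordinatewise. Adding a scalar to a vector means adding it to every coordinate.

### 3.1 The potential

Let $R_x$ contain each element $i$ independently with probability $1-e^{-kx_i}$, and let $F(x)=\mathbb Ef(R_x)$. Then
$$\partial_iF(x)=k\,\mathbb E\big[f(R_x\cup\{i\})-f(R_x)\big]\in[0,k].\tag{7}$$
By monotonicity and submodularity, $\nabla F$ is coordinatewise nonincreasing and $\langle\nabla F(x),o\rangle\ge1-F(x)$.

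For a parameter $\alpha\in[0,1]$, define
$$\psi(x)=F(x)+\alpha e^{-|x|},\qquad g=\nabla\psi=\nabla F-\alpha e^{-|x|}.$$
The two properties of $F$ give
$$\langle g(y),o\rangle\ge1-\psi(y),\tag{8}$$
$$g(y')\le g(y)+|y'-y|\qquad\text{whenever }y\le y'.\tag{9}$$

The core of the proof is the following procedure, which we call a *stage*.

**Proposition 7.** Let $0<\delta\le1/20$ and $\tau=\sqrt\delta$. Suppose that $|x^0|<1$ and $\psi(x^0)\ge1-2\delta$. In $O(N/\tau)$ rounds one can find a chain $x^0\le x^1\le\dots\le x^\ell$ such that:

- consecutive points satisfy $|x^{t+1}-x^t|\le2\tau$;
- every point satisfies $\psi(x^t)\ge1-2\delta$;
- the last point satisfies $|x^\ell|\ge1$ or $\psi(x^\ell)\ge1-\delta$.

Failure probability $\pi$ is achieved with $\mathrm{poly}(n,1/\delta,\log(1/\pi))$ queries.

Sections 3.2–3.4 prove the proposition. The following lemma certifies the gain of each move.

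**Lemma 8 (filtering).** Let $\phi$ be a $C^1$ function whose gradient satisfies (9). Let $x=u_0\le u_1\le\dots\le u_p$, let $0\le\Delta_s\le u_s-u_{s-1}$, and let $z=x+\sum_s\Delta_s$. For every real $t$,
$$\phi(z)-\phi(x)\ge\sum_{s=1}^p\big\langle\nabla\phi(u_s)+t-|u_s-x|,\ \Delta_s\big\rangle-\frac{t^2}2 .$$

*Proof.* By (9), the function $\Phi(u)=\phi(u)-\frac12(|u|-|x|-t)^2$ has a coordinatewise nonincreasing gradient. Add the vectors $\Delta_s$ to $x$ in order. While adding $\Delta_s$ we stay below $u_s$, so
$$\Phi(z)-\Phi(x)\ge\sum_s\langle\nabla\Phi(u_s),\Delta_s\rangle .$$
Finally, $\phi(z)\ge\Phi(z)$ and $\phi(x)=\Phi(x)+t^2/2$. ∎

### 3.2 Probes, epochs and preparation

Let $\zeta=\delta/100$. To *probe* a point $y$ is to obtain estimates with
$$\psi(y)-\zeta\le\hat\psi(y)\le\psi(y),\qquad g(y)-\zeta\le\hat g(y)\le g(y).$$
To do so, estimate $F$ and the expectations in (7) to accuracy $\zeta/2$ using fresh samples, and shift the estimates down by $\zeta/2$. Any list of points can be probed in one round. We will make $\mathrm{poly}(n,1/\delta)$ probes. By Hoeffding's inequality and a union bound, the stated number of queries makes them all accurate with probability at least $1-\pi$. We assume from now on that they are.

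A stage maintains a current point $x$, initially $x^0$, and a probability vector $v$, initially uniform. The output chain consists of the successive values of $x$. Two stopping rules apply throughout.

1. In every round we also probe $x$. If any probed point $y$ has $\hat\psi(y)\ge1-\delta$, we move to $y$ and end the stage.
2. We end the stage as soon as $|x|\ge1$.

Every probed point will satisfy $y\ge x$ and $|y-x|\le2\tau$. If rule 1 does not apply, then (8) shows that every probed point satisfies
$$\langle\hat g(y),o\rangle\ge\delta-2\zeta.\tag{10}$$

The stage is divided into *epochs*. An epoch that starts at $x^*$ ends as soon as a move makes $|x-x^*|>\tau$, and then a new epoch starts. The vector $v$ is retained between epochs. Each epoch begins with a preparation and then repeats the main iteration of Section 3.3. An epoch may end during its preparation.

The preparation finds a small random shift after which all partial derivatives are at most $O(\tau)$ in expectation. It consists of two *passes*, with parameters
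$$(\beta,M)=\Big(K\tau,\ \frac{\delta}{8N}\Big)\qquad\text{and then}\qquad(\beta,M)=\Big(\tau,\ \frac{K\delta}{8N}\Big).$$

> **A pass.** Start with weights $p_i=1$ for all $i$. Repeat the following until $N$ vectors have been recorded.
>
> Put $u=Mp/|p|$, probe $x+u$, and let $X=\{i:\hat g_i(x+u)>\beta\}$. Let $u_X$ be $u$ with the coordinates outside $X$ set to zero.
>
> - If $|u_X|\ge M/K$, move to $x+u_X$.
> - Otherwise, record $u$, call the elements of $X$ *high* for this record, and multiply their weights by $K$.

In both passes $M\le\beta/2$. Lemma 8, applied to $\psi$ with $t=0$ and the chain $x\le x+u$, shows that a move increases $\psi$ by at least
$$(\beta-M)\frac MK\ge\frac{\tau^3}{16N}.\tag{11}$$

A record at most doubles $|p|$. So an element that is high for $t$ records of a pass satisfies $K^t\le n2^N$. By the choice of $N$ and $K\ge16$, this gives $t\le N/2$. Thus **each element is high for at most half the records of each pass.**

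After both passes, let $J$ be the sum of all records of the first pass and of $B$ independent, uniformly chosen records of the second pass. This random vector has at most $N^B\le n$ possible values, and
$$|J|\le\frac\delta8+\frac{BK\delta}{8N}\le\frac\delta4 .$$
For the rest of the epoch, define
$$\phi(y)=\mathbb E_J\,\psi(y+J)-\frac\delta4|y|,\qquad q(y)=\mathbb E_J\,\hat g(y+J)-\frac\delta4 .$$
To *evaluate* $q(y)$, we probe $y+J$ for every possible value of $J$. We have $\nabla\phi-\zeta\le q\le\nabla\phi$.

**Lemma 9.** During the rest of the epoch, the following hold.

(a) The gradient $\nabla\phi$ satisfies (9). Hence $q(y')\le q(y)+|y'-y|+\zeta$ whenever $y\le y'$.

(b) If $z\ge x$, then $\psi(z)-\psi(x)\ge\phi(z)-\phi(x)$.

(c) Unless the stage ends, every evaluation satisfies $\langle q(y),o\rangle\ge\delta/2$.

(d) If $y\ge x$ and $|y-x|\le\tau$, then $q(y)\le5\tau$.

*Proof.* Part (a) follows by averaging (9). By (9) and $|J|\le\delta/4$ we have $\nabla\phi\le g$, which gives (b). Part (c) follows from (10), since $\delta-2\zeta-\delta/4\ge\delta/2$.

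For (d), fix an element $i$. Suppose that one of the summands of $J$ is a record $u$ for which $i$ is not high. Say it was made with threshold $\beta$, when the current point was $x'$. Then $x'+u\le y+J$ and $|y-x'|\le2\tau$. By (9),
$$g_i(y+J)-\delta/4\le\beta+\zeta+2\tau .$$
The first pass always supplies such a record, with $\beta=K\tau$. The second supplies one with $\beta=\tau$, except with probability at most $2^{-B}\le1/K$. Therefore $\partial_i\phi(y)\le\tau+\tau+\zeta+2\tau\le5\tau$. ∎

### 3.3 The main iteration

Put
$$\theta=\frac{\ln K}{5\tau},\qquad h=\frac1{16\theta K^2},\qquad T=\left\lceil\frac{10h}{\delta}\right\rceil,\qquad \eta=\frac hT .$$
Then $5\tau/(16N)\le h\le\tau/4$, $\theta\le1/h$ and $\eta\le\delta/10$. A main iteration takes two rounds.

**First round.** Evaluate $q$ at the points $y_s=x+s\eta v$ for $1\le s\le T$.

**Second round.** Do the following for all $s$ in parallel. Write $q_i=q_i(y_s)$, and relabel the coordinates (for this $s$ only) so that the positive values are $q_1\ge\dots\ge q_r>0$. Define
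$$d_j=\frac{v_jq_j}4\ \ (1\le j\le r),\qquad D_j=\sum_{i\le j}d_i,\qquad y_s^j=y_s+\sum_{i\le j}d_i\mathbf e_i\ \ (0\le j\le r).$$
Evaluate $q$ at $y_s^1,\dots,y_s^r$. Call $j\in[r]$ *kept* if
$$q_j(y_s^j)-D_j\ge\frac{q_j}{2K},$$
and *dropped* otherwise. Put
$$\Gamma_s=\frac1{2K}\sum_{j\text{ kept}}d_jq_j\ \ge0 .$$

By Lemma 9(d), $q_i\le5\tau$, so $D_r\le5\tau/4$. All probes are therefore within $h+5\tau/4+\delta/4\le2\tau$ of $x$, as promised.

The iteration ends with one of two actions.

**Reweighting.** Suppose that some point $y$ evaluated in this iteration satisfies
$$\sum_iv_ie^{\theta q_i(y)}\le e^{\theta\delta/4}.\tag{12}$$
Then replace $v$ by the probability vector proportional to $\big(v_ie^{\theta q_i(y)}\big)_i$.

**Moving.** Otherwise, form a candidate $z_t$ for each $t\in[T]$. Starting from $x$:

- for each $s\le t$, add $\eta v_i$ to every coordinate $i$ with $q_i(y_s)+(t-s)\eta>0$;
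- then add $d_j\mathbf e_j$ for every $j$ kept at $y_t$.

Move to the candidate that maximizes the known quantity
$$G_t=\eta\sum_{s=1}^t\sum_iv_i\max\{q_i(y_s),-(t-s)\eta\}+\Gamma_t-\frac{h\eta}2 .$$
This move also has length at most $2\tau$.

**Lemma 10.** Every candidate satisfies $\psi(z_t)-\psi(x)\ge G_t$.

*Proof.* Apply Lemma 8 to $\phi$, with parameter $t\eta$ and the chain
$$x\le y_1\le\dots\le y_t\le y_t^1\le\dots\le y_t^r .$$
Using $\nabla\phi\ge q$ and the definition of a kept index, we get
$$\phi(z_t)-\phi(x)\ge\eta\sum_{s=1}^t\sum_iv_i\max\{q_i(y_s)+(t-s)\eta,\,0\}+\Gamma_t-\frac{t^2\eta^2}2 .$$
Now use $\max\{a+b,0\}=\max\{a,-b\}+b$, together with
$$\eta^2\sum_{s=1}^t(t-s)-\frac{t^2\eta^2}2=-\frac{t\eta^2}2\ge-\frac{h\eta}2 .$$
This gives $\phi(z_t)-\phi(x)\ge G_t$. Lemma 9(b) completes the proof. ∎

The next two lemmas show that some $G_t$ is large whenever reweighting is impossible. Define
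$$E(u)=\frac{e^{\theta u}-1}\theta,\qquad \xi(u)=\begin{cases}u,&u\ge0,\\E(u),&u\le0.\end{cases}$$
For $0\le u\le5\tau$ we have $e^{\theta u}\le K$, and hence
$$E(u)\le Ku,\qquad E(u)\le u+\theta Ku^2.\tag{13}$$

**Lemma 11.** If no evaluated point satisfies (12), then for every $s\in[T]$,
$$\sum_iv_i\,\xi\big(q_i(y_s)\big)+\frac{\Gamma_s}h\ge\frac\delta5 .$$

*Proof.* Fix $s$ and use the notation of the second round. Put $\sigma_j=1$ if $j$ is dropped and $\sigma_j=-1$ if $j$ is kept. Choose $p\in\{0,\dots,r\}$ to maximize $\sum_{j\le p}\sigma_jd_j$. Let $I$ be the set of dropped indices $j\le p$. The maximum is nonnegative, so
$$\sum_{j\in I}d_j\ge D_p/2.\tag{14}$$

By maximality, $\sum_{p<j\le p'}\sigma_jd_j\le0$ for every $p'>p$. The numbers $q_1,\dots,q_r$ are positive and nonincreasing, so summation by parts gives $\sum_{p<j\le r}\sigma_jd_jq_j\le0$. Consequently,
$$\sum_{j\in[r]\setminus I}d_jq_j\le2\sum_{j\text{ kept}}d_jq_j=4K\Gamma_s.\tag{15}$$

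Let $\bar q_i=q_i/(2K)$ for $i\in I$, and $\bar q_i=q_i$ for all other $i\in[n]$. Lemma 9(a) gives
$$q(y_s^p)\le\bar q+D_p+\zeta .$$
For $i\in I$, this follows by comparing $y_s^p$ with $y_s^i$ and using that $i$ is dropped. For other $i$, compare $y_s^p$ with $y_s$.

Since (12) fails at $y_s^p$,
$$\sum_iv_ie^{\theta\bar q_i}\ge e^{\theta(\delta/4-D_p-\zeta)}\ge1+\theta(\delta/4-D_p-\zeta).$$
Apply the first inequality of (13) on $I$ and the second on $[r]\setminus I$. This gives
$$\frac\delta4-D_p-\zeta\ \le\ \sum_iv_iE(\bar q_i)\ \le\ \sum_iv_i\xi(q_i)-\frac12\sum_{j\in I}v_jq_j+\theta K\sum_{j\in[r]\setminus I}v_jq_j^2 .$$
Recall that $v_jq_j=4d_j$. By (14), the middle term on the right is at most $-D_p$. By (15), the last term is at most $16\theta K^2\Gamma_s=\Gamma_s/h$. Cancel $D_p$ and use $\delta/4-\zeta\ge\delta/5$. ∎

**Lemma 12.** If no evaluated point satisfies (12), then $\max_tG_t\ge\tau^3/(64N)$.

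*Proof.* Fix $s$, and let $Y$ be uniform on $\{0,\eta,\dots,(T-s)\eta\}$. For $u\ge0$,
$$\Pr[Y>u]\le\max\{0,1-u/h\}\le e^{-\theta u}.$$
Hence, for $a<0$,
$$\mathbb E\max\{a,-Y\}=-\int_0^{|a|}\Pr[Y>u]\,du\ge-\int_0^{|a|}e^{-\theta u}\,du=\xi(a).$$
For $a\ge0$ we have $\mathbb E\max\{a,-Y\}=a=\xi(a)$.

Average $G_t$ over $t\in[T]$ and exchange the sums over $s$ and $t$:
$$\frac1T\sum_{t=1}^TG_t\ge\eta\sum_{s=1}^T\left(\frac{T-s+1}T\sum_iv_i\,\xi\big(q_i(y_s)\big)+\frac{\Gamma_s}h\right)-\frac{h\eta}2 .$$
Since $\Gamma_s\ge0$, Lemma 11 shows that the $s$-th parenthesis is at least $\frac{T-s+1}T\cdot\frac\delta5$. The average is therefore at least
$$\frac{h\delta}{10}-\frac{h\eta}2\ge\frac{h\delta}{20}\ge\frac{\tau^3}{64N}.\qquad∎$$

### 3.4 Proof of Proposition 7

Until the stage ends, every one or two rounds produce a move, a reweighting or a record. We count each kind.

*Moves.* Apart from a final move under stopping rule 1, each move increases $\psi$ by at least $\tau^3/(64N)$. This follows from (11) and Lemmas 10 and 12. Each such move starts at a point with $\psi<1-\delta+\zeta<1$, and initially $\psi\ge1-2\tau^2$. So there are at most $128N/\tau+1$ of them.

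*Reweightings.* The quantity $\sum_io_i\ln v_i$ starts at $-\ln n$ and is never positive. By (12) and Lemma 9(c), a reweighting increases it by at least
$$\theta\langle q(y),o\rangle-\frac{\theta\delta}4\ge\frac{\theta\delta}4=\frac{\tau\ln K}{20}.$$
So there are at most $5N/\tau$ reweightings.

*Records.* Every epoch starts with $|x|<1$, and every epoch but the last increases $|x|$ by more than $\tau$. So there are at most $1/\tau+1$ epochs. Each has at most $2N$ records.

The stage therefore ends within $O(N/\tau)$ rounds. Each round has $O(Tn^2)$ probes. The three properties of the chain follow from the stopping rules and from the bounds on the length and gain of each move. ∎

### 3.5 Combining the stages

Assume $\varepsilon\le1/100$. We let the accuracy parameter grow geometrically, since the gains of earlier stages pay for the coarser accuracy of later ones. A related schedule appears in the streaming algorithm of [HMM26]. For $j\ge0$, put
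$$\delta_j=\varepsilon(21/20)^j,\qquad \alpha_j=1-20(\delta_j-\varepsilon),\qquad \psi_j(x)=F(x)+\alpha_je^{-|x|}.$$
Then $\alpha_0=1$ and $\alpha_{j+1}=\alpha_j-\delta_j$.

Start at $x=0$. For $j=0,1,\dots$, run a stage with parameters $(\alpha_j,\delta_j)$ from the current point, as long as $|x|<1$ and $\alpha_j\ge1/4$.

The hypotheses of Proposition 7 hold. The condition $\alpha_j\ge1/4$ gives $\delta_j\le\varepsilon+3/80\le1/20$. Initially $\psi_0(0)\ge1$. If stage $j$ ends with $|x|<1$, then $\psi_j(x)\ge1-\delta_j$, and so
$$\psi_{j+1}(x)\ge1-2\delta_j\ge1-2\delta_{j+1}.\tag{16}$$
There are $O(\log(1/\varepsilon))$ stages, and the total number of rounds is
$$\sum_jO\big(N/\sqrt{\delta_j}\big)=O\big(N/\sqrt\varepsilon\big).$$

**Lemma 13.** This process yields a point $\bar x\ge0$ with $|\bar x|\le1$ and $F(\bar x)\ge1-1/e-3\varepsilon$.

*Proof.* Let $j$ be the last stage. If it ends at a point $x$ with $|x|<1$, then $\alpha_{j+1}<1/4$. By (16),
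$$F(x)\ge1-\tfrac1{10}-\tfrac14>1-1/e,$$
and we take $\bar x=x$.

Otherwise, the chain of stage $j$ has consecutive points $x\le x'$ with $|x|<1\le|x'|$. Choose $a\in[0,1]$ so that $\bar x=(1-a)x+ax'$ has $|\bar x|=1$. The function $e^{-t}$ has second derivative at most $1$ for $t\ge0$, so
$$(1-a)e^{-|x|}+ae^{-|x'|}\le\frac1e+\frac{|x'-x|^2}8\le\frac1e+\frac{\delta_j}2 .$$
The function $F$ is concave along the segment, because $x'-x\ge0$ and $\nabla F$ is nonincreasing. Both endpoints satisfy $\psi_j\ge1-2\delta_j$. Therefore
$$F(\bar x)\ge1-\frac52\delta_j-\frac{\alpha_j}e=1-\frac1e-\frac52\varepsilon+\Big(\frac{20}e-\frac52\Big)(\delta_j-\varepsilon)\ge1-\frac1e-3\varepsilon .\qquad∎$$

### 3.6 Proof of Theorem 2

**Rounding.** The marginals $1-e^{-k\bar x_i}$ of $R_{\bar x}$ sum to at most $k$. Given marginals with sum at most $k$, randomized pipage rounding [CCPV11] outputs a set of size at most $k$ whose expected value is at least that of independent sampling with those marginals. It makes no queries. We thus obtain a feasible set $S$ with $\mathbb Ef(S)\ge F(\bar x)$.

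**Removing the normalization.** For a general $f$, query all singletons in one round and let $s^*=\max_if(\{i\})$. Then $s^*\le\mathrm{OPT}\le ks^*$. The case $s^*=0$ is trivial. Otherwise, one of the $O(\varepsilon^{-1}\log n)$ values $\nu=s^*(1+\varepsilon)^t\le ks^*$, with $t=0,1,\dots$, satisfies
$$(1-\varepsilon)\,\mathrm{OPT}\le\nu\le\mathrm{OPT}.$$
For this value, the monotone submodular function $\min\{f/\nu,1\}$ satisfies our normalization.

Run the algorithm for all values of $\nu$ in parallel, with sample sizes that give total failure probability at most $\varepsilon$ for the correct value. A run that exceeds the round or query bounds proved above is stopped and returns $\emptyset$. In one last round, evaluate all returned sets and output the best. Its expected value is at least
$$(1-\varepsilon)^2\,(1-1/e-3\varepsilon)\,\mathrm{OPT}\ge(1-1/e-5\varepsilon)\,\mathrm{OPT}.$$

The algorithm makes $\mathrm{poly}(n,1/\varepsilon)$ queries in $O(N/\sqrt\varepsilon)$ rounds. Replacing $\varepsilon$ by $\varepsilon/50$ proves the theorem. ∎
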